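\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Metastates of the Sherrington--Kirkpatrick model]{The Sherrington--Kirkpatrick spin glass along the volume sequence: Metastates, chaotic size dependence, and cluster points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the large-volume behavior of the Sherrington--Kirkpatrick model for a fixed realization of the couplings. We identify its Aizenman--Wehr and Newman--Stein metastates at every positive temperature and every external field, without perturbing the Hamiltonian and without thinning the sequence of volumes. In zero field the Newman--Stein metastate converges almost surely and equals the Aizenman--Wehr metastate. In non-zero field it diverges almost surely, but converges in law to a mixture driven by an explicit Gaussian process. Whenever replica symmetry is broken, almost surely every probability measure on spin configurations is a cluster point of the Gibbs measures, subject only to spin-flip symmetry in zero field. The main step shows that the overlap array forgets the system of size $n-M$ as soon as $M\to\infty$. The proofs rest on the joint law of the local fields of two replicas, exponential tilts of this law, and the overlap between systems of different sizes.

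\medskip\noindent
\emph{Keywords:} Gibbs measures; metastates; chaotic size dependence; spin glasses; overlaps; Ruelle cascades.\\
\emph{MSC2020:} Primary 60K35; Secondary 82B44, 82D30.
\end{abstract}
\maketitle

\section{Introduction}

When the disorder of a spin system is fixed and the volume $n$ grows, the Gibbs measures $\mu_n$ need not converge. This is called \emph{chaotic size dependence} \cite{NS92}. The set of cluster points of $(\mu_n)$ records which states occur. \emph{Metastates} are probability measures on states which record how often they occur.

\textit{Newman--Stein metastate.} This is the limit of the empirical measures
\[
\overline\kappa_N=\frac1N\sum_{n=1}^N\delta_{\mu_n}.
\]
The general theory produces a limit only after passing to a suitable subsequence of volumes \cite{NS97}. K\"ulske \cite{Ku} showed that along the full sequence the limit may exist only in law.

\textit{Aizenman--Wehr metastate.} Here one takes a joint limit in law of the disorder and of $\mu_n$, and then conditions on the disorder \cite{AW}.

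Newman and Stein developed the metastate for spin glasses, with Parisi's solution of the Sherrington--Kirkpatrick (SK) model as the point of comparison. Metastates have since been computed for mean-field models with a finite-dimensional order parameter \cite{Ku,KK}, and for the Hopfield model in its replica symmetric regime \cite{BG}. For the SK model itself, Newman and Stein related non-self-averaging to chaotic size dependence \cite{NS92}. They also showed that every spin configuration recurs in every finite window if the temperature tends to zero with the volume \cite{NS03}. Recently, Aronow and Lopatto \cite{AL} identified the limit in law of the overlap array in unperturbed mixed even $p$-spin models, including the SK model. That theorem concerns one volume at a time. To our knowledge, it has remained open whether the empirical metastate of the SK model converges, what its limit is, and what the cluster points are at a fixed low temperature. This paper answers these questions.

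\subsection{The SK model and its limiting states}
Let $(g_{ij})_{1\le i<j}$ be independent standard Gaussians, with $g_{ji}=g_{ij}$ and $g_{ii}=0$. Fix $\beta>0$ and $h\in\R$, and set
\[
\mu_n(\sigma)=\frac1{Z_n}\exp\Big(\frac\beta{\sqrt n}\sum_{1\le i<j\le n}g_{ij}\sigma_i\sigma_j+h\sum_{i\le n}\sigma_i\Big),\qquad\sigma\in\{\pm1\}^n .
\]
We extend $\mu_n$ to $\Omega=\{\pm1\}^\N$ by independent fair spins. Spaces of probability measures carry the weak topology. Independent samples $\sigma^1,\sigma^2,\dots$ from $\mu_n$ are called replicas, and $R_{ll'}=n^{-1}\sum_{i\le n}\sigma_i^l\sigma_i^{l'}$ is their overlap array.

For a probability measure $\zeta$ on $[0,1]$, write $\zeta(r)=\zeta([0,r])$ and let $\Phi$ solve
\[
\partial_r\Phi=-\frac{\beta^2}2\big(\partial_x^2\Phi+\zeta(r)(\partial_x\Phi)^2\big),\qquad\Phi(1,x)=\log\cosh x .
\]
From now on $\zeta$ is the \emph{Parisi measure}, the unique minimizer \cite{AC2} of
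\[
\mathcal P(\zeta)=\log2+\Phi(0,h)-\frac{\beta^2}2\int_0^1r\zeta(r)\,dr .
\]
Put $u=\partial_x\Phi$, $\eta=\min\supp\zeta$ and $\eta^*=\max\supp\zeta$. One has $\eta>0$ if and only if $h\ne0$. \emph{Replica symmetry is broken} if $\eta<\eta^*$. For $h=0$ this means $\beta>1$; see \cite{Ch2}.

Let $G$ be the Ruelle cascade with overlap law $\zeta$ \cite{Pa}. It is a random probability measure on the sphere of radius $\sqrt{\eta^*}$ in a Hilbert space, and its support is ultrametric. Given samples $\alpha^l$ from $G$, define an array $\mathsf R$ with unit diagonal by $\mathsf R_{ll'}=\alpha^l\cdot\alpha^{l'}$ if $h\ne0$. If $h=0$, set $\mathsf R_{ll'}=\epsilon_l\epsilon_{l'}\,\alpha^l\cdot\alpha^{l'}$ with independent fair signs $\epsilon_l$.

Let $w_1,w_2,\dots$ be independent centered Gaussian fields on $\supp G$ with covariance $\beta^2(\alpha\cdot\alpha'-\eta)$. For $z\in\R^\N$ and $s\in\{\pm1\}^k$ put
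\begin{equation}\label{weights}
A(s)=\int G(d\alpha)\exp\sum_{i\le k}s_i\big(h+z_i+w_i(\alpha)\big).
\end{equation}
If $h=0$, we take $z=0$ and use $A(s)+A(-s)$ in place of $A(s)$. Normalizing these weights gives a random probability measure on $\{\pm1\}^k$. Their laws are consistent in $k$, by (F5) below. They therefore define a probability measure $\kappa_z$ on $\mathcal M_1(\Omega)$, which we call the \emph{$z$-tilted metastate}.

\subsection{Main results}
Table~\ref{tab} summarizes the results. We go through its lines in order.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|c|c}
 & $h=0$ & $h\neq0$\\ \hline
Cluster points, $\eta<\eta^*$ & all flip-symmetric measures & all of $\mathcal M_1(\Omega)$\\
AW-metastate & $\kappa_0$ & $\E\,\kappa_{Z(1)}$\\
NS-metastate & $\kappa_0$, almost surely & $\int_0^1\kappa_{Z(t)}\,dt$, only in law\\
Overlap of volumes $cn$ and $n$ & $0$ & $q(c)$\\
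NS-metastate of the overlap law & \multicolumn{2}{c}{that of the cascade, almost surely}
\end{tabular}
\medskip
\caption{Size dependence in the SK model.}\label{tab}
\end{table}

\subsection{Cluster points}
In the spin glass phase, size dependence is as wild as the symmetry permits.

\begin{theorem}\label{thm:CP}
Suppose that replica symmetry is broken. Almost surely, the set of cluster points of $(\mu_n)$ is $\mathcal M_1(\Omega)$ if $h\ne0$. If $h=0$, it is almost surely the set of all measures invariant under $\sigma\mapsto-\sigma$.
\end{theorem}

\subsection{Aizenman--Wehr metastate}
Let $\kappa$ be the average of $\kappa_z$ over independent centered Gaussians $z_i$ of variance $\beta^2\eta$. For $h=0$ we have $\kappa=\kappa_0$.

\begin{theorem}\label{thm:AW}
For all $\beta$ and $h$, the pair $(g,\mu_n)$ converges in law to $(g,\mu)$, where $\mu$ has law $\kappa$ and is independent of $g$. Thus the Aizenman--Wehr metastate is unique and equals $\kappa$.
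\end{theorem}

This statement involves a single volume. It can also be deduced from \cite{AL} by the standard cavity computation; compare \cite{AJ} for generic models. The next two theorems involve many volumes at once.

\subsection{Newman--Stein metastate}
Suppose first that $h\ne0$. For $|x|\le\eta$ let
\[
\Psi(x)=\E\big[u(\eta,h+Y)\,u(\eta,h+Y')\big],
\]
where $(Y,Y')$ is centered Gaussian with variances $\beta^2\eta$ and covariance $\beta^2x$. For $c\in(0,1]$ let $q(c)$ be the unique solution in $[0,\eta]$ of
\begin{equation}\label{fixed}
q=\Psi(\sqrt c\,q).
\end{equation}
Let $Z(t)=(Z_i(t))_{i\in\N}$, $t>0$, consist of independent centered Gaussian processes with
\begin{equation}\label{covZ}
\E Z_i(s)Z_i(t)=\beta^2\sqrt{s/t}\;q(s/t),\qquad s\le t .
\end{equation}
Lemma~\ref{lem:Psi} shows that these objects are well defined.

\begin{theorem}\label{thm:NS}
Let $\beta>0$ be arbitrary.
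\begin{enumerate}
\item If $h=0$, then $\overline\kappa_N\to\kappa_0$ almost surely.
\item If $h\neq0$, then $\overline\kappa_N\to\int_0^1\kappa_{Z(t)}\,dt$ in law. The limit is not deterministic, and almost surely the sequence $(\overline\kappa_N)$ does not converge.
\end{enumerate}
\end{theorem}

The number $q(c)$ is the overlap between samples from the volumes $cn$ and $n$; see Section~\ref{sec:two}.

\subsection{Overlap distributions}
In contrast to the spins, the overlaps lose their memory quickly at every value of $h$. Let $\F_m$ be generated by the couplings among the first $m$ sites, and let $\la\cdot\ra$ denote the average over replicas.

\begin{theorem}\label{thm:forget}
Let $f$ be a continuous function of finitely many overlaps, and let $\varepsilon>0$. There is $c>0$ such that for all $1\le M\le n$,
\[
\P\Big(\big|\E[\la f(R)\ra\mid\F_{n-M}]-\E f(\mathsf R)\big|>\varepsilon\Big)\le c^{-1}e^{-cM}.
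\]
Moreover, let $P_n$ be the law of $R_{12}$ under $\mu_n\otimes\mu_n$, and $P$ the law of $\mathsf R_{12}$ given $G$. Then $N^{-1}\sum_{n\le N}\delta_{P_n}$ converges almost surely to the law of $P$.
\end{theorem}

The case $M=n$ is the SK case of the theorem of Aronow and Lopatto, whose proof studies the spins of several replicas jointly. We need the conditional statement, and we prove it by an argument based on local fields, without using \cite{AL}.

\subsection{Method and earlier ideas}
We take up the questions that Koskinen and K\"ulske \cite{KK} studied for spherical ferromagnets in random fields. There, the state in volume $n$ is a family of pure states reweighted by the exponential of a sum of independent disorder variables. Limit theorems for this sum give the metastates. Large tilts select pure states, and a zero-one law gives the cluster points.

In the SK model two such sums appear. First, the last $M$ spins reweight the states by a product of $M$ random factors, as in the cavity picture of \cite{ASS}. Theorem~\ref{thm:forget} says that this erases the past. Second, a fixed site feels the field $\beta n^{-1/2}\sum_jg_{ij}\sigma_j$. The part of this field that is common to all pure states plays the role of the rescaled random walk in \cite{KK}, and $Z$ replaces their rescaled Brownian motion. This part vanishes exactly when $h=0$, which explains the dichotomy in Theorem~\ref{thm:NS}.

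We also use the interpolation of Guerra \cite{Gu}, in Talagrand's two-replica form \cite{Ta1}, and the diffusion of Auffinger and Chen \cite{AC2}. Integration by parts in the local fields follows Ghirlanda and Guerra \cite{GG} and Chatterjee \cite{Cha2}. The use of Hermite expansions for chaos comes from \cite{Cha1}, and equation \eqref{fixed} first appeared in Chen's work on disorder chaos \cite{Ch1}.

\medskip\noindent\textbf{Reading guide.}
Section~\ref{sec:FV} fixes notation and states the results we quote. Section~\ref{sec:asym} proves Theorem~\ref{thm:forget}. Section~\ref{sec:two} computes overlaps between different volumes, and Section~\ref{sec:meta} proves Theorems~\ref{thm:CP}--\ref{thm:NS}. Two computations are placed in the appendices.

\section{Finite-volume Gibbs states}\label{sec:FV}

\subsection{Quoted results}
Let $B$ be a Brownian motion, and define
\[
dX_r=\beta^2\zeta(r)u(r,X_r)\,dr+\beta\,dB_r,\qquad X_0=h,\qquad m_r=u(r,X_r).
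\]
An array $(r_{ll'})$ is \emph{ultrametric} if $r_{ab}\ge\min(r_{ac},r_{bc})$ for all distinct $a,b,c$. Put
\[
\D_p(\psi)=\int\psi\,d\zeta+\sum_{l=2}^p\psi(r_{1l})-p\,\psi(r_{1,p+1}).
\]
The \emph{Ghirlanda--Guerra identities} state that $\E f\D_p(\psi)=0$ for all $p\ge1$, all bounded measurable $\psi$, and all bounded measurable functions $f$ of the first $p$ replicas. We use the following facts.

\begin{enumerate}
\item[(F1)] $n^{-1}\E\log Z_n\to\mathcal P(\zeta)$ \cite{Gu,Ta1}.
\item[(F2)] For any probability measure in place of $\zeta$, the function $\Phi(r,\cdot)$ is even, $|u|<1$, $0<\partial_xu\le1$, and $(m_r)$ is a martingale. In the supremum norm, $\Phi$ and $u$ depend Lipschitz continuously on the distribution function of that measure in $L^1[0,1]$ \cite{AC2,JT}.
\item[(F3)] For $r\in\supp\zeta$ we have $\E m_r^2=r$ and $\beta^2\,\E[\partial_xu(r,X_r)^2]\le1$ \cite{AC1,Ch2}.
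\item[(F4)] If $h\ne0$ and $\varepsilon>0$, then $\E\la\one\{R_{12}\le\eta-\varepsilon\}\ra\le Ce^{-cn}$ \cite{Ta2,Ch2}.
\item[(F5)] An exchangeable ultrametric array with values in $[0,1]$ that satisfies the Ghirlanda--Guerra identities has, off the diagonal, the law of $(\alpha^l\cdot\alpha^{l'})$. Reweighting $G$ by $\cosh(x+w_1(\alpha))$ does not change this law. The difference $\E\log\int\cosh(x+w_1)\,dG-\Phi(\eta,x)$ does not depend on $x$ \cite{BS,Pa}.
\end{enumerate}
Differentiating the last statement shows that, for $h\neq0$,
\begin{equation}\label{meanmag}
\int\kappa_z(d\mu)\,\mu(\sigma_1)=u(\eta,h+z_1).
\end{equation}

\subsection{Subsystems and cavity representation}
For finite $V\subset\N$, let $G_{V,n}$ be the Gibbs measure on $\{\pm1\}^V$ with couplings $\beta g_{ij}/\sqrt n$ and field $h$. We always have $|V|/n\to1$, and overlaps in this system are normalized by $|V|$. We write $\F^I$ for the $\sigma$-algebra of all couplings with no endpoint in $I$. The symbol $\P$ includes the sampling of replicas, and $\approx$ denotes equality up to an error that tends to zero in probability.

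\begin{lemma}\label{lem:remove}
Suppose that $J\subset V$ has bounded size, and that $\chi_n:\{\pm1\}^{V\setminus J}\to[0,1]$ depends arbitrarily on the couplings. Then $\E\la\chi_n\ra_V\to0$ if and only if $\E\la\chi_n\ra_{V\setminus J}\to0$.
\end{lemma}
\begin{proof}
Let $T(\sigma)$ be the sum, over the spins in $J$, of the exponential of the terms involving $J$. The marginal of $G_{V,n}$ has density $D=T/\la T\ra_{V\setminus J}$ with respect to $G_{V\setminus J,n}$. For fixed $\sigma$, the variable $T(\sigma)$ is independent of $\F^J$, and $T^{\pm1}$ have bounded moments of every order. By the inequalities of Jensen and H\"older, $\E\la D^2\ra_{V\setminus J}$ and $\E\la D^{-2}\ra_V=\E\la D^{-1}\ra_{V\setminus J}$ are bounded. Apply the Cauchy--Schwarz inequality.
\end{proof}

Fix $k$, write $[n]=\{1,\dots,n\}$, and call $V=[n]\setminus[k]$ the \emph{cavity system}. Up to a factor $\exp O(n^{-1/2})$, which comes from the couplings inside $[k]$, the marginal of $\mu_n$ on $[k]$ is
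\begin{equation}\label{cavity}
\nu_n(s)\propto\Big\la\exp\sum_{i\le k}s_i\big(h+\gamma_i(\sigma)\big)\Big\ra_V,\qquad\gamma_i(\sigma)=\frac\beta{\sqrt n}\sum_{j\in V}g_{ij}\sigma_j .
\end{equation}

\begin{lemma}\label{lem:cavity}
Consider cavity systems in volumes $n_1,\dots,n_d\to\infty$, possibly conditioned on events in $\F^{[k]}$. If $h=0$, let $d=1$. Suppose that their overlap arrays converge jointly to independent copies of $\mathsf R$. Suppose also that samples from two different systems satisfy
\[
(n_an_b)^{-1/2}\sum_j\sigma^{(a)}_j\sigma^{(b)}_j\approx\widehat C_{ab},
\]
with the sum over their common sites. Here $\widehat C$ is $\F^{[k]}$-measurable, $\widehat C_{aa}=\eta$, and $\widehat C$ converges jointly with the arrays to a positive semidefinite matrix $C$ independent of them.

Then $(\widehat C,\nu_{n_1},\dots,\nu_{n_d})$ converges in law to the following limit. Given $C$, sample independent centered Gaussian vectors $(z_i^{(a)})_{a\le d}$, $i\le k$, with covariance $\beta^2C$. Given these, the $d$ measures are independent, with the laws of the $k$-site marginals under $\kappa_{z^{(a)}}$.
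\end{lemma}
\begin{proof}
Given the cavity systems and their replicas, the fields $\gamma_i(\sigma^l)$ are Gaussian, with covariances determined by the overlaps. For bounded continuous $\psi$, joint moments of the averages $\la\psi(\gamma)\ra$ are therefore expectations of bounded continuous functions of finitely many overlaps, and they converge. The limiting covariance is that of
\[
z_i^{(a)}+w_i^{(a)}(\alpha^l)+\beta\sqrt{1-\eta^*}\,\xi_i^{a,l},
\]
multiplied by $\epsilon_l$ if $h=0$, where the $\xi$'s are independent standard Gaussians. Truncating the exponentials in \eqref{cavity} causes a uniformly small error in $L^1$, so the weights converge in law. Averaging over $\xi$ multiplies all weights by one constant. The total weight is at least $2^k$, so normalization is continuous.
\end{proof}

\section{Asymptotic analysis of finite-volume Gibbs states}\label{sec:asym}

The aim of this section is the following proposition, which holds equally along subsequences. Put $N=|V|$.

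\begin{proposition}\label{prop:main}
Suppose that $I\subset V$ has size $M\to\infty$, and that $E\in\F^I$ are events with $\log\P(E)=o(M)$. Then, under $\P(\cdot\mid E)$, the overlap array of $G_{V,n}$ converges in law to $\mathsf R$.

Suppose in addition that $h\ne0$. Let $\rho\in[-1,1]^V$ be sampled, independently of the replicas, from an $\F^I$-measurable law. Then $N^{-1}\rho\cdot\sigma^1\approx N^{-1}\rho\cdot\sigma^2$.
\end{proposition}

\subsection{Local fields of two replicas}
The local fields of replica $l$ are $y_i^l=h+\beta n^{-1/2}\sum_{j\in V}g_{ij}\sigma_j^l$. For $q\in[0,1]$, let $X^1,X^2$ be copies of $X$ that agree up to time $q$ and evolve independently afterwards. Given these paths, let $S^1,S^2$ be independent signs with means $\tanh X_1^1$ and $\tanh X_1^2$. Denote the law of $(S^1,S^2,X^1_1,X^2_1)$ by $\Lambda_q$.

If $h=0$, define $\Lambda_{-q}$ by changing the signs of $S^2$ and $X^2_1$. If $h\ne0$, set $\Lambda_{-q}=\Lambda_0$; this choice is irrelevant by (F4). The map $q\mapsto\Lambda_q$ is weakly continuous.

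\begin{lemma}\label{lem:local}
Suppose that $K:\{\pm1\}^2\times\R^2\to\R$ is bounded, with bounded first and second derivatives, and let $\varepsilon>0$. There are $c,C>0$ such that for every nonempty $I\subset V$,
\[
\P\Big(\Big|\frac1{|I|}\sum_{i\in I}K(\sigma_i^1,\sigma_i^2,y_i^1,y_i^2)-\Lambda_{R_{12}}(K)\Big|>\varepsilon\Big)\le Ce^{-c|I|}.
\]
\end{lemma}

The proof is in Appendix~\ref{app:GT}. It also shows that (F4) holds for $G_{V,n}$.

\subsection{Integration by parts}
For the rest of the proof of Proposition~\ref{prop:main} we work under $\P(\cdot\mid E)$. The errors in Lemma~\ref{lem:local} and in (F4) still vanish, because $\log\P(E)=o(M)$. The couplings that touch $I$ remain independent standard Gaussians.

Put $x_l=N^{-1}\rho\cdot\sigma^l$, with $\rho=0$ if $h=0$. Pass to a subsequence along which $(R,x)$ converges in law, and keep the same letters for the limit. A \emph{function of the first $p$ replicas} is a function of $(R_{ll'},x_l)_{l,l'\le p}$.

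Let $F$ be smooth with bounded derivatives of order at most three, including order zero. Define
\[
\varphi(q)=\Lambda_q\big(F(y^1)s^2\big),\qquad\mathcal C(q)=\beta^{-2}\Lambda_q\big(F(y^1)(y^2-h)\big)-q\,\E F'(X_1),
\]
where $(s^1,s^2,y^1,y^2)$ denotes the coordinates. By Lemma~\ref{lem:diff}, for $q\ge0$ we have $\varphi(q)=\E[F(X_1)m_q]$ and
\begin{equation}\label{Cq}
\mathcal C(q)=q\varphi(1)+\varphi(q)-\int\big[(r\wedge q)\varphi(r)+(r\vee q)\varphi(q)\big]\zeta(dr).
\end{equation}
If $h=0$, both functions are odd.

\begin{lemma}
For $a,b\le p$ and every bounded measurable function $f$ of the first $p$ replicas,
\begin{equation}\label{stein}
\E f\Big[\sum_{l\le p}\varphi(R_{al})R_{bl}-p\,\varphi(R_{a,p+1})R_{b,p+1}-\mathcal C(R_{ab})\Big]=0 .
\end{equation}
With $\mathcal C$ given by \eqref{Cq}, this also holds for $F(x)=e^{\lambda x}$.
\end{lemma}
\begin{proof}
It suffices to treat continuous $f$. For $i\in I$, Gaussian integration by parts in $(g_{ij})_{j\in V}$ gives
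\[
\beta^{-2}\E\la fF(y_i^a)(y_i^b-h)\ra=\E\Big\la f\Big[F'(y_i^a)R_{ab}+F(y_i^a)\Big(\sum_{l\le p}\sigma_i^lR_{bl}-p\,\sigma_i^{p+1}R_{b,p+1}\Big)\Big]\Big\ra+o(1).
\]
The same computation gives $\E\la(y_i^b-h)^2\ra\le\beta^2+2\beta^2\E\la|y_i^b-h|\ra$. So these second moments are bounded, and we may truncate the factor $y_i^b-h$. Average over $i\in I$ and apply Lemma~\ref{lem:local} to each term. Terms that involve a single replica are covered by the first marginal of $\Lambda_q$, which does not depend on $q$. This proves \eqref{stein}. The last claim follows by dominated convergence, since $X_1$ has Gaussian tails.
\end{proof}

\subsection{Large tilts and ultrametricity}
Take $F(x)=e^{\lambda x}/\E e^{\lambda X_1}$ and write $\varphi=1-e_\lambda$ on $[0,1]$. By Lemma~\ref{lem:diff}, $\varphi$ is non-decreasing, and
\begin{equation}\label{elambda}
C^{-1}e^{-2\beta^2\lambda q}\le e_\lambda(q)\le Ce^{-2\beta^2\lambda q},\qquad q\in[0,1],\ \lambda\ge0 .
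\end{equation}
Recall that all overlaps are nonnegative if $h\neq0$. If $h=0$, the law of $R$ is invariant under flipping any replica. Set $r_{ll'}=|R_{ll'}|$, $q=R_{12}$, and
\[
D_l=\big(\varphi(R_{1l})-\varphi(R_{2l})\big)(R_{1l}-R_{2l})\ge0 .
\]
Add \eqref{stein} for $(a,b)=(1,1),(2,2)$, and subtract it for $(1,2),(2,1)$. For $q\ge0$, formula \eqref{Cq} gives
\[
\mathcal C(1)-\mathcal C(q)=(\varphi(1)-\varphi(q))(1-q)-\int(r-q)_+(\varphi(r)-\varphi(q))\,\zeta(dr).
\]
The first term cancels against $D_1+D_2$. Hence, for $f$ supported on $\{q>0\}$,
\begin{equation}\label{sym}
\E f\Big[\sum_{l=3}^pD_l-pD_{p+1}+2\int(r-q)_+\big(e_\lambda(q)-e_\lambda(r)\big)\zeta(dr)\Big]=0 .
\end{equation}

\begin{lemma}\label{lem:ultra}
Almost surely on $\{q>0\}$, either $R_{13}=R_{23}$, or both are at least $q$, or both are at most $-q$. Consequently $r$ is ultrametric and $R_{12}R_{13}R_{23}\ge0$.
\end{lemma}
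\begin{proof}
Take $p=2$ and $f=\one\{q>0\}/e_\lambda(q)$ in \eqref{sym}. This gives $\E[\one\{q>0\}D_3/e_\lambda(q)]\le1$. Let $v<v'$ be the values of $R_{13},R_{23}$ when these differ, and let $\lambda\to\infty$. If $0\le v<q$, then $(e_\lambda(v)-e_\lambda(v'))/e_\lambda(q)\to\infty$ by \eqref{elambda}. The case $-q<v'\le0$ is symmetric. If $v<0<v'$, then $\varphi(v')-\varphi(v)\to2$ while $e_\lambda(q)\to0$. In all three cases $D_3/e_\lambda(q)\to\infty$, so they have probability zero by Fatou's lemma. The remaining assertions follow by exchangeability and, for negative $q$, by flip symmetry.
\end{proof}

\subsection{Ghirlanda--Guerra identities}
Let $\psi_v(r)=(r-v)_+$.

\begin{lemma}\label{lem:hinge}
Let $f$ and $v$ be bounded functions of the first $p$ replicas, with $v\in\{0,1,r_{12},\dots,r_{1p}\}$. Then $\E f\D_p(\psi_v)=0$.
\end{lemma}
\begin{proof}
The case $v=1$ is trivial. Letting $\lambda\to\infty$ in \eqref{stein} with $a=b$ gives
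\begin{equation}\label{linear}
\E f\Big[\int r\,\zeta(dr)+\sum_{l\le p,\,l\ne a}r_{al}-p\,r_{a,p+1}\Big]=0 .
\end{equation}
This is the case $v=0$. By the symmetries, it remains to treat $v=q=R_{12}>0$.

By Lemma~\ref{lem:ultra}, if $R_{1l}\ne R_{2l}$, then these overlaps have the same sign and $\min(r_{1l},r_{2l})=q$. So $D_l/e_\lambda(q)$ converges boundedly to $|r_{1l}-r_{2l}|$. Replace $f$ by $f/e_\lambda(q)$ in \eqref{sym} and let $\lambda\to\infty$:
\[
\E f\Big[\sum_{l=3}^p|r_{1l}-r_{2l}|-p|r_{1,p+1}-r_{2,p+1}|+2\int\psi_q\,d\zeta\Big]=0 .
\]
Add \eqref{linear} for $a=1$, subtract it for $a=2$, and divide by two. By ultrametricity $(r_{1l}-r_{2l})_+=\psi_q(r_{1l})$, and also $\psi_q(r_{12})=0$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:GG}
The array $r$ satisfies the Ghirlanda--Guerra identities, with test functions that may depend on $x$.
\end{lemma}
\begin{proof}
Fix $v\in[0,1)$ and a function $0\le f\le1$ of the first $p$ replicas. For $j\ge p$, let $a_j$ be the largest element of $\{0,r_{12},\dots,r_{1j}\}$ not exceeding $v$. Let $b_j$ be the smallest element of $\{1,r_{12},\dots,r_{1j}\}$ exceeding $v$. Write $v=\theta a_j+(1-\theta)b_j$ and
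\[
d_j=\theta\psi_{a_j}+(1-\theta)\psi_{b_j}-\psi_v .
\]
This function is nonnegative and vanishes outside $(a_j,b_j)$. It is at most $r-a_j$ on $(a_j,v]$ and at most $b_j-r$ on $(v,b_j)$. In particular it vanishes at $r_{12},\dots,r_{1j}$, and
\[
d_j(r_{1,j+1})\le\delta_j:=(b_j-a_j)-(b_{j+1}-a_{j+1}).
\]
Lemma~\ref{lem:hinge} gives $\E f\D_j(\psi_v+d_j)=0$, and exchangeability gives $\E f\D_j(\psi_v)=\E f\D_p(\psi_v)$. Therefore
\[
\E f\D_p(\psi_v)=\E f\Big[j\,d_j(r_{1,j+1})-\int d_j\,d\zeta\Big]\le j\,\E\delta_j .
\]
Since $\sum_j\delta_j\le1$, the right side has lower limit zero. Thus $\E f\D_p(\psi_v)\le0$ for all $v$.

Now take $F=\tanh$, so that $\varphi(q)=\Lambda_q(s^1s^2)$. Lemma~\ref{lem:local} with $K=s^1s^2$ and $I=V$ shows that $\varphi(R_{12})=R_{12}$ almost surely. By (F3), $\varphi(r)=r$ on $\supp\zeta$. So \eqref{stein} with $a=b=1$ reads $\E f\D_p(r^2)=0$. Since $\int_0^1\psi_v(r)\,dv=r^2/2$, continuity in $v$ forces $\E f\D_p(\psi_v)=0$ for every $v$. These functions and the constants span a dense subspace of $C[0,1]$, and $\D_p(1)=0$.
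\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemmas~\ref{lem:ultra} and \ref{lem:GG} and (F5), the array $r$ has the law of the cascade. If $h=0$, Lemma~\ref{lem:ultra} shows that $R_{ll'}=\epsilon_l\epsilon_{l'}r_{ll'}$ for some signs. Flip symmetry lets us take these signs fair and independent. Hence $R$ has the law of $\mathsf R$.

Now let $h\ne0$. We must show that $x_1=x_2$. Fix $v\in(\eta,\eta+1)$ and put $\theta=\zeta([0,v))>0$. Among $L$ replicas, let $S$ be the set of those whose overlap with all the others is less than $v$. Lemma~\ref{lem:GG} and ultrametricity give
\[
\P(1\in S)=\prod_{j=1}^{L-1}\Big(1-\frac{1-\theta}j\Big)\asymp L^{\theta-1}.
\]
On $\{R_{12}<v\}$ they also give
\[
\P(1,2\in S\mid R_{12},x_1,x_2)=p_L:=\prod_{j=2}^{L-1}\Big(1-\frac{2(1-\theta)}j\Big)\asymp L^{2\theta-2}.
\]
Let $c_l$ be $x_l$ minus the average of $x$ over $S$. The Cauchy--Schwarz inequality in $\R^V$ passes to the limit and yields
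\[
\Big(\sum_{l\in S}c_l^2\Big)^2=\Big(\sum_{l\in S}c_lx_l\Big)^2\le\sum_{l,l'\in S}c_lc_{l'}(R_{ll'}-\eta)\le\big(1+(v-\eta)|S|\big)\sum_{l\in S}c_l^2 .
\]
Consequently,
\[
\sum_{l,l'\in S}(x_l-x_{l'})^2=2|S|\sum_{l\in S}c_l^2\le4|S|+2(v-\eta)|S|(|S|-1).
\]
Take expectations, divide by $L(L-1)p_L$, and let $L\to\infty$. The first term on the right contributes $O(L^{-\theta})$, so
\[
\E[(x_1-x_2)^2;R_{12}<v]\le2(v-\eta)\theta .
\]
On $\{R_{12}\ge v\}$, the conditional probability that $R_{13},R_{23}<v$, given $(R_{12},x_1,x_2)$, is $\theta/2$. Comparing $x_1$ and $x_2$ with $x_3$ gives
\[
\tfrac\theta2\,\E[(x_1-x_2)^2;R_{12}\ge v]\le8(v-\eta)\theta .
\]
Hence $\E(x_1-x_2)^2\le18(v-\eta)$. Let $v\downarrow\eta$.
\end{proof}

\subsection{Averages along the volume sequence}

\begin{lemma}\label{lem:SLLN}
Let $(W_n)$ be uniformly bounded and adapted to a filtration $(\mathcal G_n)$, and let $a\in\R$. Suppose that $\E[W_n\mid E_n]\to a$ along every subsequence and for all events $E_n\in\mathcal G_{n-\lfloor\sqrt n\rfloor}$ with $\P(E_n)\ge n^{-2}$. Then $N^{-1}\sum_{n\le N}W_n\to a$ almost surely.
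\end{lemma}
\begin{proof}
Let $W_n'=\E[W_n\mid\mathcal G_{n-\lfloor\sqrt n\rfloor}]$. By hypothesis, each of the events $\{\pm(W_n'-a)>\varepsilon\}$ has probability less than $n^{-2}$ for large $n$. Thus $W_n'\to a$ almost surely. The differences $W_n-W_n'$, $n\le N$, are orthogonal at distances above $\sqrt N$, so their average has variance $O(N^{-1/2})$. It therefore tends to zero almost surely along geometric sequences. Boundedness extends this to all $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forget}]
Suppose that the bound fails for $c=1/j$, for every $j$. Then we obtain $M_j\to\infty$ and events $E_j\in\F_{n_j-M_j}$ of probability at least $e^{-M_j/j}$, on which the deviation exceeds $\varepsilon$ and has a fixed sign. This contradicts Proposition~\ref{prop:main}. For the second assertion, polynomials in the integrals $\int\psi\,dP_n$ have the form $\la f(R)\ra$. Apply Lemma~\ref{lem:SLLN} to a countable dense family of them.
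\end{proof}

\section{Overlaps between different volumes}\label{sec:two}

Fix $k\ge0$. For $n<n'$, let $V=[n]\setminus[k]$ and $V'=[n']\setminus[k]$. Sample $\tau$ from $G_{V,n}$ and $\sigma$ from $G_{V',n'}$, independently given the couplings, and put
\[
Q(\tau,\sigma)=\frac1n\sum_{i\in V}\tau_i\sigma_i .
\]

\subsection{Zero field}

\begin{lemma}\label{lem:zero}
Suppose that $h=0$ and $\sqrt{n'}\le n\le(1-(\log n')^{-1/8})n'$. Then
\[
\E\la Q^2\ra\le C\exp\big(-c(\log n')^{1/8}\big).
\]
\end{lemma}
\begin{proof}
Let $N=|V'|$ and $f=\la\sigma_i\sigma_j\ra_{V'}$ for two distinct sites $i,j\in V$. Expanding $Q^2$ gives
\[
\E\la Q^2\ra\le n^{-1}+\|\E[f\mid\F_n]\|_2 .
\]
Expand $f$ in orthonormal Hermite polynomials of the couplings. These are indexed by multigraphs $a$ on $V'$, and the coefficients are $\hat f(a)=\E\partial^af/\sqrt{a!}$. Changing the signs of all couplings at one site changes the sign of $f$ if that site is $i$ or $j$, and leaves $f$ unchanged otherwise. So $\hat f(a)=0$ unless the vertices of odd degree are exactly $i$ and $j$.

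Such a multigraph with $d$ edges has at most $d-1$ further vertices. There are thus at most $N^{d-1}(d+1)^{2d}$ of them. The derivative $\partial^af$ is $(\beta/\sqrt{n'})^d$ times a joint cumulant of $d+1$ signs, and this cumulant is at most $(d+1)^{d+1}$ in absolute value. The squared coefficients of degree $d$ therefore sum to at most $\beta^{2d}(d+1)^{4d+2}/N$. With $D=\lfloor\sqrt{\log N}\rfloor$, the degrees $d\le D$ contribute $O(N^{-1/2})$ in total.

Multigraphs having an edge of multiplicity at least three contribute at most $\sum_e\E(\partial_e^3f)^2=O(N^{-1})$.

Every remaining multigraph has more than $D/2$ distinct edges, and hence at least $\sqrt D-2$ vertices other than $i,j$. The coefficients are invariant under permutations of $V'\setminus\{i,j\}$, and conditioning on $\F_n$ keeps only the multigraphs inside $V$. Hence
\[
\|\E[f\mid\F_n]\|_2^2\le CN^{-1/2}+(n/n')^{\sqrt D-2},
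\]
which gives the claim.
\end{proof}

\subsection{Non-zero field}

\begin{lemma}\label{lem:Psi}
Suppose that $h\ne0$. Equation \eqref{fixed} has a unique solution $q(c)\in[0,\eta]$ for each $c\in(0,1]$. For $c<1$ it is the only solution in $[-\eta,\eta]$. The function $q$ is continuous, $q(1)=\eta$, and $q(c)>\Psi(0)>0$. The kernel \eqref{covZ} is continuous and positive semidefinite, so $Z$ exists and has a measurable version.
\end{lemma}
\begin{proof}
The Hermite expansion gives $\Psi(x)=\sum_ja_jx^j$ with $a_j\ge0$. The function $u(\eta,\cdot)$ is odd, strictly increasing and bounded, and $h\ne0$. Hence $a_0>0$, $a_1>0$, and $a_j>0$ for some $j\ge2$. Since $X_\eta=h+\beta B_\eta$, fact (F3) gives $\Psi(\eta)=\eta$ and $\Psi'(\eta)\le1$.

For $c<1$, the map $q\mapsto\Psi(\sqrt cq)$ is thus a contraction of $[-\eta,\eta]$ that preserves $[0,\eta]$. For $c=1$, strict convexity gives $\Psi(x)>x$ on $[0,\eta)$. Uniqueness implies continuity, and $q(c)\ge a_0+a_1\sqrt c\,a_0$.

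Finally, let $x_0\equiv\eta$ and $x_{j+1}(c)=\sqrt c\,\Psi(x_j(c))$. Then $x_j(c)\to\sqrt c\,q(c)$. With $c=(s\wedge t)/(s\vee t)$, the kernel $\sqrt c=e^{-|\log s-\log t|/2}$ is positive semidefinite. By Schur's product theorem, so is every $x_j(c)$.
\end{proof}

\begin{proposition}\label{prop:cross}
Suppose that $h\ne0$ and $n/n'\to c\in(0,1)$. Then $Q(\tau,\sigma)\to q(c)$ in probability.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:remove}, a relation $\approx$ between overlaps is preserved when one sample is drawn instead from its system with a bounded set of sites deleted. Deleted spins are set to zero. By a diagonal argument, the same holds for sets whose size diverges slowly enough. In particular it suffices to treat $k=1$.

\emph{Step 1: the overlap is constant under the Gibbs measures.} Apply Proposition~\ref{prop:main} to the larger system, with $I=V'\setminus V$ and $\rho=\tau$ extended by zero. This gives $Q(\tau,\sigma^1)\approx Q(\tau,\sigma^2)$. Hence $Q(\tau,\sigma)\approx Q(\tau,\sigma^\circ)$, where $\sigma^\circ$ is sampled from the larger system with a slowly growing set $I\subset V$ deleted.

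Now apply Proposition~\ref{prop:main} to the smaller system, with this $I$ and with $\rho$ the restriction of $\sigma^\circ$ to $V$. This gives $Q(\tau^1,\sigma^\circ)\approx Q(\tau^2,\sigma^\circ)$. Altogether,
\[
Q(\tau^1,\sigma^1)\approx Q(\tau^2,\sigma^2).
\]
Next, draw $(\tau^2,\sigma^2)$ from the systems with slowly growing sets $I_1\subset V$ and $I_2\subset V'\setminus V$ deleted. We obtain $Q(\tau,\sigma)\approx\widehat Q$, where $\widehat Q$ is the Gibbs average of the overlap between these reduced systems. It is measurable with respect to $\F^{\{1\}\cup I_1\cup I_2}$.

\emph{Step 2: the joint limit.} Pass to a subsequence along which $\widehat Q$ converges in law to some $Q_\infty$. By Proposition~\ref{prop:main}, the array of the larger system is asymptotically independent of $\F^{I_2}$. That $\sigma$-algebra determines both $\widehat Q$ and the smaller system. Likewise, the array of the smaller system is asymptotically independent of $\F^{I_1}$. So the two arrays converge to independent copies of $\mathsf R$, independent of $Q_\infty$.

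Fix $L$ and $\varepsilon>0$. With positive probability, $L$ replicas in each system have all mutual overlaps below $\eta+\varepsilon$. This event is independent of $Q_\infty$. By exchangeability of the sites, overlaps in the larger system change by $o(1)$ in probability when computed on $V$ only. On that event the two averages of $L$ replicas, restricted to $V$, have in the limit normalized squared length at most $\eta+\varepsilon+1/L$ and inner product $Q_\infty$. It follows that $|Q_\infty|\le\eta$ almost surely.

\emph{Step 3: the fixed point equation.} Restore site $1$. By Lemma~\ref{lem:remove}, the overlap between samples from $\mu_n$ and $\mu_{n'}$ is still $\approx\widehat Q$. For continuous $\psi$, symmetry among the first $n$ sites gives
\[
\E[Q_\infty\psi(Q_\infty)]=\lim\E\big[\mu_n(\sigma_1)\,\mu_{n'}(\sigma_1)\,\psi(\widehat Q)\big].
\]
By Lemma~\ref{lem:cavity} with $C_{12}=\sqrt c\,Q_\infty$, together with \eqref{meanmag}, the right side equals $\E[\Psi(\sqrt c\,Q_\infty)\psi(Q_\infty)]$. Hence $Q_\infty$ solves \eqref{fixed} almost surely, and so $Q_\infty=q(c)$.
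\end{proof}

\section{Metastates}\label{sec:meta}

We use one observation throughout. Changing finitely many couplings multiplies $\mu_n$ by a density $1+O(n^{-1/2})$. The cluster points of $(\mu_n)$ and of $(\overline\kappa_N)$ are therefore unaffected, and Kolmogorov's zero-one law applies to them.

\subsection{Aizenman--Wehr metastate}
\begin{proof}[Proof of Theorem~\ref{thm:AW}]
Proposition~\ref{prop:main} and Lemma~\ref{lem:cavity} with $d=1$ identify the limit in law of every finite marginal of $\mu_n$. So the law of $\mu_n$ converges to $\kappa$. Setting any fixed finite family of couplings to zero does not change this limit. Hence $\mu_n$ is asymptotically independent of that family.
\end{proof}

\subsection{Chaotic size dependence}
\begin{proof}[Proof of Theorem~\ref{thm:CP}]
Let $U$ be an open set with $\kappa(U)>0$. By Theorem~\ref{thm:AW} and the reverse Fatou lemma, $(\mu_n)$ has a cluster point in $\overline U$ with positive probability, and hence almost surely. Using a countable base, we see that almost surely every point of $\supp\kappa$ is a cluster point. For $h=0$ every $\mu_n$ is flip-symmetric, and so is every cluster point.

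It remains to prove the following. Every strictly positive probability vector $\nu$ on $\{\pm1\}^k$ lies in the support of the law of the normalized weights \eqref{weights}. For $h=0$, we then apply this to symmetric $\nu$ before symmetrizing the weights.

Choose $\eta<v'<v<\eta^*$. By the Ghirlanda--Guerra identities, with positive probability $\supp G$ contains points $\alpha_t$, $t\in\{\pm1\}^k$, whose mutual overlaps are below $v'$. Condition on such a $G$ and on $z$, and put
\[
f_t(\alpha)=\frac{\big((\alpha\cdot\alpha_t)\wedge v-v'\big)_+}{v-v'} .
\]
By ultrametricity, at most one $f_t$ is non-zero at each point of $\supp G$. Also $G(f_t=1)>0$, because $v<\eta^*$.

On an ultrametric set, every nonnegative non-decreasing function of the overlap is a positive semidefinite kernel. Both $(r\wedge v-v')_+$ and $r-\eta-(r\wedge v-v')_+$ are such functions. Hence each $f_t$ belongs to the Cameron--Martin space of $w_i$. For any constants $L$ and $b_t$, the shifts
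\[
w_i\mapsto w_i+\sum_t(L+b_t)\,t_i\,f_t
\]
therefore leave the support of the law of the normalized weights unchanged. As $L\to\infty$, dominated convergence shows that the shifted weights satisfy
\[
e^{-kL}A(s)\to e^{kb_s}A_0(s),\qquad A_0(s)=\int_{\{f_s=1\}}G(d\alpha)\exp\sum_{i\le k}s_i\big(h+z_i+w_i(\alpha)\big)>0 .
\]
Take a point $a$ with positive coordinates in the support of the law of $A_0$, and choose $b_s$ so that $e^{kb_s}a(s)=\nu(s)$. Then $\nu$ lies in the support of the limiting law of the normalized weights. Since supports are closed, it lies in the support of the original law as well.
\end{proof}

\subsection{Newman--Stein metastate}
\begin{proof}[Proof of Theorem~\ref{thm:NS}(1)]
It suffices to treat a smooth function $\Theta$ of the $k$-site marginal, and we may replace this marginal by $\nu_n$ from \eqref{cavity}. Put $W_n=\E[\Theta(\nu_n)\mid\F^{[k]}]$. This is a function of the couplings inside $[n]\setminus[k]$. Proposition~\ref{prop:main} and Lemma~\ref{lem:cavity} verify the hypothesis of Lemma~\ref{lem:SLLN} for the filtration of these couplings. Thus $N^{-1}\sum_{n\le N}W_n\to\kappa_0(\Theta)$ almost surely.

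It remains to show that $Y_N=N^{-1}\sum_{k<n\le N}(\Theta(\nu_n)-W_n)$ tends to zero almost surely. Let $\nabla$ be the gradient in the variables $(g_{ij})_{i\le k<j}$. Differentiating \eqref{cavity} gives
\[
\partial_{g_{ij}}\Theta(\nu_n)=\frac\beta{\sqrt n}\la\sigma_j\chi_{n,i}(\sigma)\ra_V,\qquad|\chi_{n,i}(\sigma)|\le C\prod_{i'\le k}\cosh\gamma_{i'}(\sigma),
\]
where $\chi_{n,i}$ does not depend on $j$. Given the cavity system and $\sigma$, the fields $\gamma_{i'}(\sigma)$ are Gaussian with variance at most $\beta^2$. So the variables $\chi_{n,i}$ have bounded moments of every order. For $n<n'$, H\"older's inequality and $|Q|\le1$ give
\[
\big\|\nabla\Theta(\nu_n)\cdot\nabla\Theta(\nu_{n'})\big\|_{16}\le C\sum_{i\le k}\big\|\la|Q|\,|\chi_{n,i}(\tau)\chi_{n',i}(\sigma)|\ra\big\|_{16}\le C\big(\E\la Q^2\ra\big)^{1/32}.
\]
The left side is also bounded for $n=n'$. Apart from a fraction $O((\log N)^{-1/8})$ of the pairs $n\le n'\le N$, we have $n'\ge\sqrt N$ and Lemma~\ref{lem:zero} applies. Hence
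\[
\big\||\nabla Y_N|^2\big\|_{16}\le C(\log N)^{-1/8}.
\]
The Gaussian Poincar\'e inequality in $L^{32}$, applied conditionally on $\F^{[k]}$, yields $\E Y_N^{32}\le C(\log N)^{-2}$. This is summable along geometric sequences. Boundedness of the summands completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NS}(2)]
Fix $0<t_1<\dots<t_d\le1$ and $n_a=\lceil t_aN\rceil$. Let $\Theta_1,\dots,\Theta_d$ be continuous functions of the $k$-site marginal. Apply Proposition~\ref{prop:main} successively, starting from the largest volume and conditioning on the next smaller one. It shows that the arrays of the $d$ cavity systems converge to independent copies of $\mathsf R$. By Proposition~\ref{prop:cross}, Lemma~\ref{lem:cavity} applies with $C_{ab}=\sqrt{t_a/t_b}\,q(t_a/t_b)$ for $a\le b$. Therefore
\[
\E\prod_{a\le d}\Theta_a(\mu_{n_a})\to\E\prod_{a\le d}\kappa_{Z(t_a)}(\Theta_a).
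\]
Integrate over $(t_1,\dots,t_d)\in(0,1]^d$. By dominated convergence, all joint moments of the variables $\overline\kappa_N(\Theta)$ converge to those of $\int_0^1\kappa_{Z(t)}(\Theta)\,dt$. Since $\mathcal M_1(\mathcal M_1(\Omega))$ is compact, this proves convergence in law.

For $\Theta(\mu)=\mu(\sigma_1)$, the limit is $\int_0^1u(\eta,h+Z_1(t))\,dt$ by \eqref{meanmag}. Its variance is
\[
2\int_0^1\!\!\int_0^t\big(q(s/t)-\Psi(0)\big)\,ds\,dt>0 .
\]
If $(\overline\kappa_N)$ converged with positive probability, the zero-one law would make it converge almost surely to a deterministic limit. This is impossible.
\end{proof}

\appendix
\section{Computations for the diffusion}

The Parisi equation and It\^o's formula give $d\Phi(r,X_r)=u\,dX_r-\frac12\beta^2\zeta(r)u^2\,dr$. By Girsanov's theorem, the law of $X$ has the density
\begin{equation}\label{girsanov}
\mathcal W(X)=\exp\int_0^1\zeta(r)\,d\Phi(r,X_r)=\exp\Big(\Phi(1,X_1)-\int_{[0,1]}\Phi(r,X_r)\,\zeta(dr)\Big)
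\end{equation}
with respect to the law of $h+\beta B$. The same holds for any probability measure in place of $\zeta$.

\begin{lemma}\label{lem:diff}
For $q\in[0,1]$ we have $\varphi(q)=\E[F(X_1)m_q]$, and \eqref{Cq} holds. For $F(x)=e^{\lambda x}/\E e^{\lambda X_1}$ with $\lambda\ge0$, the function $\varphi$ is non-decreasing and \eqref{elambda} holds.
\end{lemma}
\begin{proof}
Condition on the common path up to time $q$. By the martingale property, $S^2$ has conditional mean $m_q$, and $X^2_1-X_q$ has conditional mean $\beta^2m_q\int_q^1\zeta(r)\,dr$. This gives the formula for $\varphi$, and also
\[
\Lambda_q\big(F(y^1)(y^2-h)\big)=\E[F(X_1)(X_q-h)]+\beta^2\varphi(q)\int(1-r\vee q)\,\zeta(dr).
\]
Gaussian integration by parts with the density \eqref{girsanov} gives
\[
\E[F(X_1)(X_q-h)]=\beta^2\Big(q\,\E F'(X_1)+q\varphi(1)-\int(r\wedge q)\varphi(r)\,\zeta(dr)\Big).
\]
Together these prove \eqref{Cq}.

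Solutions of the stochastic differential equation are ordered by their starting points. So for increasing $F$, the function $f_r(x)=\E[F(X_1)\mid X_r=x]$ is non-decreasing. For $q<q'$, it follows that
\[
\varphi(q')-\varphi(q)=\E\operatorname{Cov}\big(f_{q'}(X_{q'}),u(q',X_{q'})\mid X_q\big)\ge0 .
\]
If $h=0$, then $\varphi(0)=0$, so the odd extension is non-decreasing too.

For \eqref{elambda}, the Parisi equation and (F2) give $\Phi(r,x)=|x|+O(1)$. Moreover,
\[
1-u(r,x)=\E\big[2/(1+e^{2X_1})\mid X_r=x\big]=e^{-2x_++O(1)},
\]
because the drift of $X$ is bounded. Now $e_\lambda(q)=\E[e^{\lambda X_1}(1-m_q)]/\E e^{\lambda X_1}$. Write both expectations with respect to the law of $h+\beta B$. The Cameron--Martin formula absorbs $e^{\lambda X_1}$ by the shift $X_r\mapsto X_r+\lambda\beta^2r$. After this shift,
\[
\mathcal W=\exp\Big(\lambda\beta^2\int(1-r)\,\zeta(dr)+O(1+\|B\|_\infty)\Big),\qquad1-m_q=\exp\big(-2\lambda\beta^2q+O(1+\|B\|_\infty)\big),
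\]
uniformly in $\lambda$ and $q$. The deterministic factor in $\mathcal W$ cancels in the ratio, and $\|B\|_\infty$ has all exponential moments.
\end{proof}

\section{Proof of Lemma~\ref{lem:local}}\label{app:GT}

\textit{Reductions.} The sites are exchangeable under $\P$. By Hoeffding's inequality for sampling without replacement, it suffices to treat $I=V$.

The matrix $(g_{ij})_{i,j\in V}$ has operator norm at most $3\sqrt N$ with probability $1-O(e^{-cN})$. On this event, replacing $n$ by $N=|V|$ changes the Hamiltonian by $o(N)$, uniformly in $\sigma$. It changes the average of $K$ by $o(1)$. Exponential estimates, including (F4), are therefore unaffected, and we may take $n=N$. By (F4) or by flip symmetry, we need only consider $R_{12}=q\ge0$.

Let $H(\sigma)=\beta N^{-1/2}\sum_{i<j}g_{ij}\sigma_i\sigma_j$. For an attainable overlap $q$ and $t\in[0,1]$, put
\[
Z_q(t)=\sum_{R_{12}=q}\exp\Big(\sum_{a=1,2}\Big(H(\sigma^a)+h\sum_i\sigma_i^a\Big)+t\sum_iK(\sigma_i^1,\sigma_i^2,y_i^1,y_i^2)\Big).
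\]
We claim that, uniformly in $q$ and $t$,
\begin{equation}\label{GT}
N^{-1}\E\log Z_q(t)\le2\mathcal P(\zeta)+t\Lambda_q(K)+Ct^2+C/N .
\end{equation}

\textit{The claim implies the lemma.} Both $\log Z_q(t)$ and $\log Z_N$ are $C\sqrt N$-Lipschitz functions of $g$. The Gibbs probability that $R_{12}=q$ and that the average of $K$ exceeds $\Lambda_q(K)+\varepsilon$ is at most
\[
Z_q(t)\,Z_N^{-2}\,e^{-Nt(\Lambda_q(K)+\varepsilon)}.
\]
Choose $t$ with $Ct\le\varepsilon/2$. By \eqref{GT}, (F1) and Gaussian concentration, this quantity is at most $e^{-Nt\varepsilon/4}$ outside an event of exponentially small probability. Sum over the at most $N+1$ values of $q$, and repeat with $-K$.

\textit{The cascade.} By (F2) and Gronwall's inequality, $\mathcal P$ and $\Lambda_q(K)$ are continuous in the distribution function with respect to $L^1$, uniformly in $q$. It thus suffices to prove \eqref{GT}, with a uniform constant, when $\zeta(r)$ is replaced by a step function on $[0,1)$ with strictly increasing values in $(0,1)$. We keep the notation $\zeta,\Phi,\Lambda_q$ for this step function.

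Let $0=r_0<\dots<r_d=1$ consist of its jump points, the endpoints, and $q$. Set $\theta_j=\zeta(r_{j-1})/2$ if $r_j\le q$, and $\theta_j=\zeta(r_{j-1})$ otherwise. Then $0<\theta_1<\dots<\theta_d<1$. Let $(v_\alpha)_{\alpha\in\N^d}$ be the cascade weights with these parameters.

We recall their basic property \cite[Theorem 2.9]{Pa}. Suppose that $U_d(\alpha)$ is a function of independent marks attached to the $d$ edges leading to $\alpha$, with $\E e^{\theta_dU_d}<\infty$. Then
\begin{equation}\label{recursion}
\E\log\sum_\alpha v_\alpha e^{U_d(\alpha)}=U_0,\qquad U_{j-1}=\theta_j^{-1}\log\E_je^{\theta_jU_j},
\end{equation}
where $\E_j$ averages over the $j$-th mark.

If the longest common prefix of $\alpha,\alpha'$ has length $j$, put $\pi^{11}=\pi^{22}=r_j$ and $\pi^{12}=\pi^{21}=r_j\wedge q$. Let $(z_i^1,z_i^2)$, $i\in V$, and $\omega$ be independent centered Gaussian fields with
\[
\E z_i^a(\alpha)z_i^b(\alpha')=\beta^2\pi^{ab},\qquad\E\,\omega(\alpha)\omega(\alpha')=\frac{\beta^2}2\sum_{a,b}(\pi^{ab})^2 .
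\]

\textit{Interpolation.} For a state $\mathbf x=(\sigma^1,\sigma^2,\alpha)$ with $R_{12}=q$ and for $\vartheta\in[0,1]$, define
\begin{align*}
\mathcal E_{\mathbf x}&=\sqrt\vartheta\,\big(H(\sigma^1)+H(\sigma^2)+\sqrt N\omega(\alpha)\big)+\sum_{a,i}\big(h+\sqrt{1-\vartheta}\,z_i^a(\alpha)\big)\sigma_i^a,\\
Y^a_{\mathbf x,i}&=h+\sqrt\vartheta\,(y_i^a-h)+\sqrt{1-\vartheta}\,z_i^a(\alpha),\\
\phi(\vartheta)&=\frac1N\E\log\sum_{\mathbf x}v_\alpha\exp\Big(\mathcal E_{\mathbf x}+t\sum_iK(\sigma_i^1,\sigma_i^2,Y^1_{\mathbf x,i},Y^2_{\mathbf x,i})\Big).
\end{align*}
Let $\Delta(\cdot,\cdot)$ denote the covariance at $\vartheta=1$ minus the covariance at $\vartheta=0$. For two states put $\delta^{ab}=N^{-1}\sigma^a\cdot\sigma'^b-\pi^{ab}$. Direct computation gives
\begin{align*}
\Delta(\mathcal E_{\mathbf x},\mathcal E_{\mathbf x'})&=\frac{N\beta^2}2\sum_{a,b}(\delta^{ab})^2+O(1),\\
\Delta(Y^a_{\mathbf x,i},\mathcal E_{\mathbf x'})&=\beta^2\sum_b\sigma_i'^b\delta^{ab}+O(N^{-1}),\\
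\Delta(Y^a_{\mathbf x,i},Y^b_{\mathbf x',j})&=\beta^2\one\{i=j\}\delta^{ab}+O(N^{-1}).
\end{align*}
Put $\mathcal L_{\mathbf x}=\mathcal E_{\mathbf x}+t\sum_{a,i}(\partial_aK)Y^a_{\mathbf x,i}$, where the coefficients $\partial_aK$ are treated as constants inside $\Delta$. Gaussian interpolation yields
\[
2N\phi'(\vartheta)=\E\Big\la\Delta(\mathcal L_{\mathbf x},\mathcal L_{\mathbf x})+t\sum_{a,b,i}(\partial_a\partial_bK)\,\Delta(Y^a_{\mathbf x,i},Y^b_{\mathbf x,i})-\Delta(\mathcal L_{\mathbf x},\mathcal L_{\mathbf x'})\Big\ra ,
\]
where $\mathbf x,\mathbf x'$ are two samples from the interpolating Gibbs measure.

For $\mathbf x=\mathbf x'$ all $\delta^{ab}$ vanish, so the first two terms are $O(Nt^2+1)$. For the last term,
\[
\Delta(\mathcal L_{\mathbf x},\mathcal L_{\mathbf x'})\ge N\sum_{a,b}\Big(\frac{\beta^2}2(\delta^{ab})^2-Ct|\delta^{ab}|\Big)-C(Nt^2+1)\ge-C'(Nt^2+1).
\]
Hence $\phi(1)\le\phi(0)+C(t^2+N^{-1})$.

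\textit{Endpoints.} Applying \eqref{recursion} to $\omega$ gives
\[
\phi(1)=N^{-1}\E\log Z_q(t)+\beta^2\int_0^1r\zeta(r)\,dr .
\]
At $\vartheta=0$ we drop the constraint $R_{12}=q$. The recursion then factorizes over the sites, so
\[
\phi(0)\le\psi(t):=\E\log\sum_\alpha v_\alpha\sum_{s^1,s^2}\exp\Big(\sum_as^a(h+z^a(\alpha))+tK\big(s^1,s^2,h+z^1(\alpha),h+z^2(\alpha)\big)\Big).
\]
Clearly $\psi''\le\|K\|_\infty^2$. At $t=0$, the recursion is solved by
\[
U_j=2\log2+\Phi(r_j,X^1_{r_j})+\Phi(r_j,X^2_{r_j}),
\]
where $X^a$ is the partial sum of the marks of $h+z^a$. Indeed, after time $q$ the two coordinates are independent. Before time $q$ they coincide, and the parameter has been halved. Thus $\psi(0)=2\log2+2\Phi(0,h)$.

Differentiating the recursion shows that $\psi'(0)$ is the mean of $K$ under the following law. The marks are reweighted by $\prod_je^{\theta_j(U_j-U_{j-1})}$, and the spins $s^a$ have conditional means $\tanh X_1^a$. This density equals
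\[
\exp\Big(\int_0^q\zeta(r)\,d\Phi(r,X^1_r)+\sum_{a=1,2}\int_q^1\zeta(r)\,d\Phi(r,X^a_r)\Big).
\]
By Girsanov's theorem, as in \eqref{girsanov}, the resulting law is $\Lambda_q$. Hence $\psi'(0)=\Lambda_q(K)$, and \eqref{GT} follows. \qed

\end{document}
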